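\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\done}{\newline\rightline{$\square$}}

\begin{document}

\title{Renormalization boxes and the failure of path connectedness for isentropes of real polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The level sets of topological entropy, or isentropes, of real polynomials of degree $d$ with real critical points are connected, and the corresponding sets for maps with plateaus are contractible. We show that for every $d\ge 3$ there is a dense set of entropies at which the polynomial isentrope is not path connected. This gives a negative answer to the question of whether polynomial isentropes are contractible. The obstruction occurs where an isentrope leaves a renormalization box through a saddle-node bifurcation.
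\end{abstract}

\section{Introduction}\label{sect:intro}
How the complexity of a map changes with its parameters is among the oldest questions in one-dimensional dynamics. In the quadratic family the topological entropy is monotonic \cite{MTh}. For real polynomials of higher degree with real critical points, Milnor \cite{Mil92} proposed that monotonicity should mean that each level set of the entropy, called an isentrope, is connected. This was proved for cubic maps by Milnor and Tresser \cite{MTr} and in all degrees by Bruin and van Strien \cite{BvS15}; Kozlovski \cite{Koz} gave a second proof using maps of constant slope. The arguments of \cite{BvS15,MTr} compare polynomials with a family of plateau maps, the stunted sawtooth maps, whose isentropes are contractible \cite{MTr}. They leave open the question of whether the polynomial isentropes are also contractible, see \cite{BvS15,vS}.

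In this paper we show that they need not be. In every degree $d\ge3$ the entropies for which the isentrope is not even path connected are dense in $[0,\log d]$.

The approach has parallels with the work of Glendinning and Hege \cite{GH} on the boundary of chaos for maps with one discontinuity. They prescribe combinatorics by placing the ends of plateaus in an expanding map. They then follow the boundary of chaos through renormalization boxes, the parameter regions on which a given induced map is defined, and check that it passes continuously from each box to the next. We adapt the first of these steps to positive entropy. Plateaus are used to construct boxes whose induced map involves all the turning points, and we then ask how an isentrope leaves such a box. For polynomials it has to cross a saddle-node bifurcation, after which at least two critical orbits escape through the same narrow channel. Along a path the time lag between these orbits has a limit. To keep the entropy constant, on the other hand, the lag must vary with the phase at which the orbits escape. For suitable boxes these requirements are incompatible.

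The closest earlier result is due to Bruin and van Strien \cite{BvS13}, who used saddle-node bifurcations to show that isentropes of sufficiently high degree need not be locally connected. A similar comb-like structure had been found for circle maps by Friedman and Tresser \cite{FT}. A comb can be contractible, so this does not decide the question above. Our result implies the failure of local connectedness in every degree $d\ge 3$, including the cubic case. One further comparison should be mentioned. Komori and Nakane \cite{KN} showed that many stretching rays of real cubic polynomials oscillate as they approach a parabolic locus. Their curves consist of maps with escaping critical points, but the oscillation has the same origin as the one found here.

Section~\ref{sect:basic} contains the definitions and the results which we quote. In section~\ref{sect:slope} we show that if the entropy is fixed then a change at one turning point must be balanced by a comparable change at another. The boxes are constructed in section~\ref{sect:boxes}. Section~\ref{sect:exit} gives a necessary condition for a path to leave a box, and section~\ref{sect:large} describes the geometry of boxes of large period. These are combined in section~\ref{sect:main} to prove the main result, Theorem~\ref{thm:main}, and section~\ref{sect:disc} is a short discussion.

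\section{Basic definitions}\label{sect:basic}
Fix $d\ge3$ and a sign $\epsilon_0\in\{-1,+1\}$. Write $b=d-1$, $\epsilon_i=(-1)^i\epsilon_0$ and $I=[0,1]$.

\begin{definition}
A $b$-modal map is a continuous map $f:I\to I$ together with points $0=c_0\le c_1\le\dots\le c_{b+1}=1$, such that $\epsilon_if$ is non-decreasing on the lap $I_i=[c_i,c_{i+1}]$, $f(0)=(1-\epsilon_0)/2$ and $f(1)=(1+\epsilon_b)/2$. We call $c_1,\dots,c_b$ the turning points. The set $\mathcal P$ consists of the $b$-modal polynomials of degree $d$ whose critical points, listed with multiplicity, are $c_1,\dots,c_b$, and $\mathcal P^\circ$ is the subset on which $0<c_1<\dots<c_b<1$. The isentropes are the sets
\[
\mathcal I(h)=\{f\in\mathcal P~|~h_{top}(f)=h\}.
\]
\end{definition}

Convergence of $b$-modal maps means uniform convergence together with convergence of the turning points. On $\mathcal P$ this is convergence of the coefficients. An itinerary of $x$ is any sequence $\omega$ with $f^n(x)\in I_{\omega_n}$ for all $n\ge0$. The laps are closed, so a point may have several itineraries. The shift on sequences is denoted by $\sigma$.

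\begin{definition}
A $b$-modal map $F$ has slope $s>1$ if $F(y)=\epsilon_isy+a_i$ on its $i$th lap. Its turning points are written $\gamma_j$. It is a model of the $b$-modal map $f$ if there is a continuous non-decreasing surjection $\pi:I\to I$ with $\pi\circ f=F\circ\pi$ and $\pi(c_j)=\gamma_j$.
\end{definition}

We use the following known results.
\begin{itemize}
\item[(F1)] A map of slope $s$ has entropy $\log s$, and a $b$-modal map of entropy $\log s>0$ has a model of slope $s$ \cite{ALM,MTh}.
\item[(F2)] Entropy is lower semicontinuous under uniform convergence of interval maps \cite{ALM}. It does not increase if a maximum or minimum is cut off by a plateau \cite{MTr}.
\item[(F3)] $\mathcal P$ is a full family \cite[Section II.4]{dMvS}. In particular, a map of slope $s>1$ with $b$ distinct turning points in $(0,1)$ is a model of some $f\in\mathcal I(\log s)$, namely a polynomial with the same kneading data.
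\item[(F4)] Let $f\in\mathcal P$. For each periodic orbit with multiplier in $[-1,1]$ there is an interval which is attracted to the orbit, contains a critical point, and has a point of the orbit in its closure. Any interval whose iterates are pairwise disjoint is attracted to such an orbit. These are Singer's theorem and the absence of wandering intervals \cite[Section II.6 and Chapter IV]{dMvS}.
\end{itemize}
We also use the standard analytic coordinates at repelling and parabolic fixed points and the Green function of a polynomial \cite{Mil06}.

For fixed $s$, define the address of a sequence $\omega$ to be the following linear function of $a=(a_0,\dots,a_b)$:
\[
\alpha_\omega(a)=-\sum_{n\ge0}\frac{a_{\omega_n}}{\epsilon_{\omega_0}\cdots\epsilon_{\omega_n}s^{n+1}} .
\]
It satisfies $\alpha_{\sigma\omega}(a)=\epsilon_{\omega_0}s\,\alpha_\omega(a)+a_{\omega_0}$. Hence if $F$ is a model of $f$ and $f^n(x)\in I_{\omega_n}$ for $0\le n<N$, then
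\begin{equation}\label{eq:address}
\pi(f^N(x))-\alpha_{\sigma^N\omega}(a)=\epsilon_{\omega_0}\cdots\epsilon_{\omega_{N-1}}s^N\big(\pi(x)-\alpha_\omega(a)\big).
\end{equation}
In particular $\pi(x)=\alpha_\omega(a)$ whenever $\omega$ is an itinerary of $x$, so $\pi$ is determined by $f$ and $F$.

Since $F(\gamma_j)=(a_{j-1}+a_j)/2$, the linear form
\[
D_j^\omega(a)=\epsilon_{j-1}\Big(\frac{a_{j-1}+a_j}{2}-\alpha_\omega(a)\Big)
\]
measures how far the $j$th turning value extends beyond the address of $\omega$. It vanishes if $\omega$ is an itinerary of $F(\gamma_j)$. The vectors $a$ of two maps with the same slope differ by an element of
\[
\mathcal E=\{u\in\mathbb R^{b+1}~|~u_0=u_b=0\},
\]
which we give the maximum norm. Note that $\dim\mathcal E=b-1\ge1$.

\begin{lemma}\label{lem:conv}
(i) If $F$ is a model of $f$, then $\pi$ is constant on any interval which is attracted to a periodic orbit of $f$.

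(ii) Suppose that $f_n\to f$ and that $f_n$ has a model $F_n$ of slope $s_n\to s>1$. Suppose also that either all the $f_n$ are in $\mathcal P$, or no turning point of $f$ is periodic. Then along a subsequence $F_n$ converges to a model of $f$ of slope $s$, and $\pi_n$ converges uniformly to the corresponding map $\pi$.
\end{lemma}

\emph{Proof:} (i) Small distances from a periodic orbit of $F$ are multiplied by $s$ at each step, so any orbit which converges to it lands on it. The image of the interval under $\pi$ is therefore countable, and so is a point.

(ii) By the Arzel\`a--Ascoli theorem it is enough to show that
\[
o(x)=\lim_{r\to0}\limsup_{n\to\infty}|\pi_n([x-r,x+r]\cap I)|
\]
vanishes for all $x$. If $k$ of the turning points of $f$ equal $x$, then a small neighbourhood of $x$ meets at most $k+1$ laps of $f_n$, and so $o(f(x))\ge s\,o(x)/(k+1)$. Since $o\le 1$, we have $o(x)=0$ unless the orbit of $x$ lands on a periodic turning point $c$. In that case the $f_n$ are polynomials and converge in $C^1$, and $c$ has multiplier zero. A fixed neighbourhood of $c$ is then attracted to a periodic orbit of $f_n$ for large $n$. Thus $o(c)=0$ by (i), and again $o(x)=0$.
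\done

\section{Maps of constant slope}\label{sect:slope}
The boxes will be constructed near maps for which all the turning points take part in the same transitive dynamics.

\begin{definition}\label{def:reg}
A map $G$ of slope $s>1$ is regular if
\begin{itemize}
\item[(i)] its turning points are distinct, and they and their images lie in $(0,1)$;
\item[(ii)] there are open intervals $V_j\ni\gamma_j$ such that, for each $j$, every non-degenerate interval has an iterate containing $V_j$;
\item[(iii)] $G^n(\gamma_j)\ne\gamma_k$ for all $j$, $k$ and $n\ge1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:regular}
The slopes of regular maps are dense in $(1,d)$.
\end{lemma}

\emph{Proof:} We work with continuous maps of $\mathbb R$ with slopes $\pm s$ and $k$ turning points, with parameters $(s,a_0,\dots,a_k)$. Call a compact interval $X$ a trap if its interior contains both its image and the turning points. The largest invariant interval containing a trap is compact, and its end points map to end points. Rescaling it to $I$ gives a $k$-modal map satisfying (i). An interval grows until it has a turning point in its interior, so it is enough to check (ii) for subintervals of $X$.

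We show by induction on $k\ge1$ that, for either orientation of the last lap and any open interval in $(1,k+1)$, there is a non-empty open set of parameters with $s$ in that interval for which (i) and (ii) hold. Such a set contains maps satisfying (iii). Indeed, for a fixed sequence of laps $G^n(\gamma_j)=\gamma_l$ is an algebraic equation in the parameters, and it is non-trivial because the coefficient of $a_j$ has leading term $\pm s^{n-1}/2$.

For $k=1$ we have the tent maps with $1<s<2$. For these (ii) is classical: after finitely many renormalizations the slope exceeds $\sqrt2$, and every interval in the core then eventually covers the core \cite{dMvS}. If $k\ge2$ and $k<s<k+1$, put the turning points at $\frac12+(j-\frac{k+1}2)/s$ with values alternately $0$ and $1$. A small neighbourhood of $[0,1]$ is a trap. For all nearby parameters an interval containing at most one turning point grows by a factor at least $s/2>1$. It therefore eventually contains an inner lap, whose image covers a neighbourhood of every turning point.

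It remains to add a turning point to a regular map $G$ with $k-1$ turning points while hardly changing the slope. Let $[x,y]$ be the smallest invariant interval containing the turning points of $G$. By (i) it lies in $(0,1)$, and by (ii) it contains the $V_j$ and is mapped onto itself. The points $x$ and $y$ are neither fixed nor interchanged, since by invariance this could happen only at $0$ and $1$. Hence $x$ is either a turning value, or the image of $y$ with $y$ a turning value. It also follows that $[x,y]$ has arbitrarily small neighbourhoods $X$ which are traps and, using (iii), that $x$ is not periodic.

Choose such an $X$. Reverse the sign of the slope to the left of a point $\gamma>x$, so close to $x$ that $X$ remains a trap, and let $\tilde G$ be any sufficiently small perturbation of the resulting map. On $X$, the map $\tilde G$ is as close to $G$ as we wish, and its turning points are close to $k$ points which are not periodic for $G$. Fix $N$ with $s^N>2^{k+1}$. There is $\eta>0$, independent of the choices above once they are small enough, such that an interval in $X$ shorter than $\eta$ meets each turning point at most once in $N$ iterates of $\tilde G$. It is then cut into at most $2^k$ pieces, and its length at least doubles. So every interval eventually has length at least $\eta$, and then contains one of a fixed finite collection of intervals. Applying (ii) for $G$ to this collection shows that under $\tilde G$ every interval eventually covers a fixed neighbourhood of each old turning point. The first or second image of one of these neighbourhoods covers a neighbourhood of $\gamma$.
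\done

For the rest of the paper $G$ is a regular map. The function $\alpha$ in the next proof solves a twisted cohomological equation of the kind used in linear response theory \cite{BS}, and the count of laps is a form of the Lasota--Yorke argument \cite{LY}.

\begin{lemma}\label{lem:balance}
There are $C>1$ and a neighbourhood $\mathcal N$ of $G$ in the set of constant slope maps with the following property. If $F\in\mathcal N$, $\omega^j$ is any itinerary of $F(\gamma_j)$, and $D_j=D_j^{\omega^j}$, then for all $u\in\mathcal E$
\begin{equation}\label{eq:balance}
\min_jD_j(u)\le-|u|/C,\qquad \max_jD_j(u)\ge|u|/C,\qquad \max_j|D_j(u)|\le C|u| .
\end{equation}
Moreover, if $F\in\mathcal N$ is a model of $f$, then $f$ has no other model of the same slope.
\end{lemma}

\emph{Proof:} By Definition~\ref{def:reg}(iii) the turning values of $G$ have unique itineraries, and the forms $D_j$ of $F$ converge to those of $G$ as $F\to G$. By compactness of the unit sphere and the symmetry $u\mapsto-u$, (\ref{eq:balance}) will follow if we show for $G$ itself that $D_j(u)\ge0$ for all $j$ implies $u=0$.

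For an interval $E$ let $\mathcal L_n(E)$ be the list of images of the laps of $G^n|_E$, and let $\ell_n$ be their number. Their total length is $s^n|E|$. Choose $N$ with $s^N>2^b$, and $\eta$ such that $G^N$ has at most $2^b$ laps on any interval shorter than $\eta$. Then
\[
\ell_{n+N}\le2^b\ell_n+d^Ns^n|E|/\eta .
\]
So there is $C'$, independent of $E$, with $\ell_n\le C's^n|E|$ for large $n$. Call an interval long if its length is at least $1/(2C')$. For large $n$ at least $s^n|E|/2$ members of $\mathcal L_n(E)$ are long.

If the orbit of $x$ contains no turning point, put $\alpha(x)=\alpha_\omega(u)$, where $\omega$ is the itinerary of $x$. This function is bounded, $\alpha(0)=\alpha(1)=0$, and
\begin{equation}\label{eq:tce}
\alpha(G(x))=\epsilon_is\,\alpha(x)+u_i\quad\textrm{on the $i$th lap}.
\end{equation}
For an interval $E=[x,y]$ with end points of this kind write $\alpha[E]=\alpha(y)-\alpha(x)$. From (\ref{eq:tce}),
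\[
\sum_{E'\in\mathcal L_1(E)}\alpha[E']=s\,\alpha[E]-2\sum_{\gamma_j\in E}D_j(u).
\]
If $N_j(m)$ is the number of members of $\mathcal L_m(E)$ containing $\gamma_j$, iteration gives
\begin{equation}\label{eq:telescope}
s^{-n}\sum_{E'\in\mathcal L_n(E)}\alpha[E']=\alpha[E]-2\sum_jD_j(u)\sum_{m<n}s^{-m-1}N_j(m).
\end{equation}
For large $n$ the left hand side has modulus at most $2C'|E|\sup|\alpha|$. Every long interval covers $\gamma_j$ within a bounded number of steps, so $\sum_ms^{-m}N_j(m)=\infty$ for each $j$. As all the $D_j(u)$ are non-negative, they all vanish. Then (\ref{eq:telescope}) shows that $\alpha$ extends to a Lipschitz function, and (\ref{eq:tce}) gives $\alpha'\circ G=\alpha'$ almost everywhere.

Let $\phi$ be either $\alpha'-\operatorname{ess\,inf}\alpha'$ or $\operatorname{ess\,sup}\alpha'-\alpha'$. For every $E$ and large $n$,
\[
\int_E\phi=s^{-n}\sum_{E'\in\mathcal L_n(E)}\int_{E'}\phi\ \ge\ \frac{|E|}2\min_{B\ {\rm long}}\int_B\phi .
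\]
Since $\operatorname{ess\,inf}\phi=0$ the minimum is zero. So $\phi$ vanishes almost everywhere on an interval, and hence on $V_1$. This holds for both choices of $\phi$, so $\alpha'$ is constant. Thus $\alpha=0$, and $u=0$ by (\ref{eq:tce}).

For the last statement, let $\omega^j$ be an itinerary of $f(c_j)$. It is an itinerary of the $j$th turning value in any model of $f$. The difference $u$ between two models of the same slope therefore has $D_j(u)=0$ for all $j$, and $u=0$ by (\ref{eq:balance}).
\done

We take $\mathcal N$ to be open and so small that its members satisfy Definition~\ref{def:reg}(i) and have slopes bounded away from one. Let $C_1$ be an upper bound for $2\log_sC$ on $\mathcal N$.

\section{Plateau maps and renormalization boxes}\label{sect:boxes}

\begin{definition}
A map $F\in\mathcal N$ of slope $s$ is cyclic if all its turning points lie on one periodic orbit. We write this orbit as $z_0,\dots,z_{p-1}$, where $z_0$ is a turning point and $\gamma_j=z_{t_j}$. The box of $F$ is
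\[
W(F)=\{f\in\mathcal I(\log s)~|~F\textrm{ is a model of }f\}.
\]
\end{definition}

If $f\in W(F)$ then the induced map $g=f^p$ takes the interval $J=\pi^{-1}(z_0)$ into itself. So $W(F)$ plays the part, within one isentrope, of the renormalization boxes of \cite{GH}.

\begin{lemma}\label{lem:box}
If $F$ is cyclic then $W(F)$ is closed in $\mathcal I(\log s)$, and both $W(F)$ and $\mathcal I(\log s)\setminus W(F)$ meet $\mathcal P^\circ$.
\end{lemma}

\emph{Proof:} The box is closed by Lemma~\ref{lem:conv} and non-empty by (F3). Adding a small non-zero $u\in\mathcal E$ to the vector $a$ of $F$ gives another map of slope $s$ in $\mathcal N$. By (F3) this is a model of a member of $\mathcal I(\log s)$, which is not in $W(F)$ by Lemma~\ref{lem:balance}. Both polynomials are in $\mathcal P^\circ$ because their models have distinct interior turning points.
\done

We need cyclic maps whose periodic orbit visits all the turning points in a bounded time and then waits for a long time near a repelling orbit.

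\begin{lemma}\label{lem:cyclic}
There is an integer $K$, depending only on $G$, such that every neighbourhood of $G$ contains cyclic maps $F_L$, indexed by an infinite set of positive integers $L$, and their limit $F_\infty$, with the following properties.
\begin{itemize}
\item[(i)] The period is $p=KL+M$, where $M$ and the times $t_j$ do not depend on $L$.
\item[(ii)] The points $z_k$ which are not turning points are bounded away from the turning points, uniformly in $L$.
\item[(iii)] $F_L^K$ has an orientation preserving fixed point $y_L$ whose orbit is uniformly bounded away from the turning points. For some $T$ independent of $L$, with $\max t_j<T\le M$,
\[
|z_{T+Ki}-y_L|\le s_L^{-K(L-i)},\qquad 0\le i\le L,
\]
where $s_L$ is the slope of $F_L$.
\end{itemize}
In particular $F_\infty$ has no periodic turning point.
\end{lemma}

\emph{Proof:} A closed interval in $V_1$ has an iterate which covers it, so $G$ has a periodic point $y\in V_1$, and its orbit contains no turning point. Let $K$ be twice its period. Choose a closed neighbourhood $B\subset V_1$ of $y$ such that $B,\dots,G^K(B)$ contain no turning point. Let $N_j\subset V_j$ be the closed $\eta$-neighbourhood of $\gamma_j$, with $\eta$ so small that it misses these intervals.

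Each of the intervals $B,N_1,\dots,N_b,B$ covers the next under some iterate of $G$. Let $M$ be the total number of steps. Since also $G^K(B)\supset B$, for each $L$ there is a point fixed by $G^{M+KL}$ which follows this chain and then lies in $B$ at the times $M+Ki$, $0\le i\le L$. Let $x_j$ be the point of its orbit closest to $\gamma_j$. These points occur during the first $M$ steps, and by restricting $L$ to an infinite set we may assume that they occur at fixed times.

Cut off $G$ at each $\gamma_j$ by the plateau which has $x_j$ as an end point. The resulting plateau map $S$ still has the periodic orbit. As $\eta\to0$ we have $S\to G$ uniformly in $L$, and so $h_{top}(S)\to h_{top}(G)$ by (F2). Let $F_L$ be a model of $S$ given by (F1), with semiconjugacy $\pi_S$. By Lemmas~\ref{lem:conv} and~\ref{lem:balance}, $F_L\to G$ and $\pi_S\to{\rm id}$ as $\eta\to0$, uniformly in $L$. Fix a small $\eta$, and pass to a subsequence on which $F_L$ converges.

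Since $F_L$ is nowhere locally constant, $\pi_S$ collapses each plateau. Thus the image $(z_k)$ of the periodic orbit contains every turning point of $F_L$. Number it from the first of the $x_j$, and let $T$ be the index at which the chain ends in $B$. The map $F_L^K$ is affine and increasing on $\pi_S(B)$, which gives (iii) with $y_L=\pi_S(y)$. The points $z_k$ with $T\le k\le T+KL$ are bounded away from the turning points. Along a subsequence the remaining points converge to a finite orbit segment of $F_\infty$ leading to $\lim y_L$. This segment cannot visit the same turning point twice, since it would then be periodic and could not lead to an orbit without turning points. This proves (ii) for large $L$, and shows that the least period is $KL+M$.
\done

\section{Leaving a box along a path}\label{sect:exit}
Let $F$ be cyclic and $f\in W(F)$. The map $F^p$ folds a neighbourhood of $z_0$ onto one side of $z_0$. We assume that this is the right hand side, the other case being the mirror image. Let $q$ be the right end point of $J$ and put $Y=\pi-z_0$. Just to the right of $q$ we have $Y>0$ and $Y\circ g=s^pY$, so $g(x)>x$ there. Since $g(J)\subset J$, it follows that $g(q)=q$ and $g'(q)\ge1$.

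\begin{definition}
A map $f\in W(F)$ is an exit if there is a continuous path $f_\tau$, $0\le\tau\le1$, in $\mathcal I(\log s)$ with $f_0=f$ and $f_\tau\notin W(F)$ for $\tau>0$.
\end{definition}

We shall see that $g'(q)=1$ at an exit. The passage of orbits through a saddle-node is well understood \cite{NPT}, and the following elementary estimate contains all that we need. Let $v(x)=g(x)-x$. Suppose that $x,\dots,g^n(x)$ lie in an interval of length $\ell$ on which $v>0$, $g'>0$ and $|g''/g'|\le C''$. Then
\begin{equation}\label{eq:dist}
\left|\log\frac{(g^n)'(x)\,v(x)}{v(g^n(x))}\right|\le C''\ell .
\end{equation}
Indeed $v(g(x))=g'(x')v(x)$ for some $x'\in(x,g(x))$, so one step contributes at most $C''v(x)$.

Suppose that $g'(q)=1$. By (\ref{eq:dist}) the limit
\[
\Phi'(x)=\lim_{n\to\infty}(g^{-n})'(x)/v(g^{-n}(x))
\]
exists locally uniformly to the right of $q$. Its integral $\Phi$, the outgoing Fatou coordinate, satisfies $\Phi\circ g=\Phi+1$. If $v>0$ to the left of $q$, then forward iterates define an incoming coordinate $\Phi_-$ there in the same way. We compare $\Phi$ with the semiconjugacy by means of
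\[
m(\theta)=\log_sY(\Phi^{-1}(\theta)).
\]
This function is continuous and non-decreasing, and we extend it to $\mathbb R$ using the relation $m(\theta+1)=m(\theta)+p$.

\begin{proposition}\label{prop:exit}
If $f$ is an exit then $g'(q)=1$. Moreover there are a set $A\subset\{1,\dots,b\}$ and real numbers $\delta_j$, $j\in A$, with the following property. For every $\theta\in\mathbb R$ there are distinct $j,k\in A$ such that
\begin{equation}\label{eq:tie}
|m(\theta+\delta_j)-m(\theta+\delta_k)-(t_k-t_j)|\le C_1 .
\end{equation}
\end{proposition}

\emph{Proof:} For $\tau>0$ choose a model $F_\tau$ of $f_\tau$ of slope $s$, with vector $a+u_\tau$, where $a$ is the vector of $F$. Then $u_\tau\ne0$. By Lemmas~\ref{lem:conv} and~\ref{lem:balance}, $u_\tau\to0$ and $\pi_\tau\to\pi$ as $\tau\to0$. Write $g_\tau=f_\tau^p$.

\medskip
\emph{Step 1: the fixed point disappears.} Since $g'(q)\neq0$, the point $q$ has a unique itinerary $\omega$. Choose $U=[q-\eta,q+\eta]$ so that $q$ is the only fixed point of $g$ in $U$ and, for small $\tau$, all points of $U$ follow $\omega$ for $p$ steps under $f_\tau$. Put $Y_\tau=\pi_\tau-\alpha_\omega(a+u_\tau)$. Then $Y_\tau\to Y$, and (\ref{eq:address}) gives $Y_\tau\circ g_\tau=s^pY_\tau$ on $U$.

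The sequence $\omega^j=\sigma^{t_j+1}\omega$ is an itinerary of $F(\gamma_j)$. If $x\in U$ then $f_\tau^{t_j}(x)$ is in one of the two laps adjacent to the $j$th turning point, so $\pi_\tau(f_\tau^{t_j+1}(x))$ does not lie beyond the $j$th turning value of $F_\tau$. By (\ref{eq:address}),
\[
D_j^{\omega^j}(u_\tau)=D_j^{\omega^j}(a+u_\tau)\ge-s^{t_j+1}|Y_\tau(x)|\ge -s^p|Y_\tau(x)|
\]
for every $j$. The first inequality in (\ref{eq:balance}) now bounds $|Y_\tau|$ from below on $U$. As $Y_\tau(q+\eta)>0$ for small $\tau$, we obtain
\begin{equation}\label{eq:lower}
Y_\tau\ge s^{-p}|u_\tau|/C>0\quad\textrm{on }U.
\end{equation}
Hence $g_\tau(x)>x$ on $U$ for all small $\tau>0$. It follows that $g'(q)=1$ and that $g(x)>x$ on $U\setminus\{q\}$.

\medskip
\emph{Step 2: the critical orbits.} For $n\ge1$ let $x_j^n(\tau)$ be the image of the $j$th critical point of $f_\tau$ under $f_\tau^{np-t_j}$. Then $x_j^n(0)\in J$. The maps $F_\tau$ and $F$ differ by $O(|u_\tau|)$, as do their turning points, so for each fixed $n$
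\begin{equation}\label{eq:upper}
Y_\tau(x_j^n(\tau))=O(|u_\tau|).
\end{equation}
If $x_j^n(0)=q$, then the number of successive preimages of $x_j^n(\tau)$ in $U$ would tend to infinity, and (\ref{eq:lower}) would contradict (\ref{eq:upper}). So $x_j^n(0)<q$.

Let $A$ be the set of $j$ such that $x_j^n(0)\in(q-\eta,q)$ for some $n$, and hence for all larger $n$. It is non-empty by (F4). Fix $n_0$ which works for all $j\in A$ and write $x_j=x_j^{n_0}$.

\medskip
\emph{Step 3: two orbits must balance.} Take any sequence $\tau\to0$. Pass to a subsequence along which itineraries of the critical values of $f_\tau$ converge to sequences $\kappa^j$. These are itineraries of $f(c_j)$, and hence of $F(\gamma_j)$. Put $D_j=D_j^{\kappa^j}$. For fixed $n$ and $N=np-t_j-1$, equation (\ref{eq:address}) shows that eventually
\begin{equation}\label{eq:DY}
s^N|D_j(u_\tau)|=|\pi_\tau(x_j^n(\tau))-\alpha_{\sigma^N\kappa^j}(a+u_\tau)| .
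\end{equation}
If $j\in A$ and $n=n_0$, then $\sigma^N\kappa^j=\omega$ and the right hand side is $Y_\tau(x_j(\tau))$.

Suppose that $j\notin A$ and $n\ge2$. We claim that the right hand side is eventually at most a constant times $|u_\tau|$, with a constant independent of $n$. First, $\alpha_{\sigma^N\kappa^j}(a)=z_0=\alpha_\omega(a)$, and any address changes by at most $|u_\tau|/(s-1)$ when $u_\tau$ is added to $a$. Second, for $k\in A$ we have $x_j^n(0)<x_k(0)$, so eventually
\[
\pi_\tau(x_j^n(\tau))\le\pi_\tau(x_k(\tau))=z_0+O(|u_\tau|).
\]
Third, $\pi_\tau(x_j^n(\tau))$ is the image under $F_\tau^p$ of a point tending to $z_0$. Since $F^p\ge z_0$ near $z_0$, it is at least $z_0-O(|u_\tau|)$. This proves the claim. As $n$ is arbitrary, $D_j(u_\tau)=o(|u_\tau|)$.

The maximum and minimum in (\ref{eq:balance}) are therefore eventually attained at distinct indices $j,k\in A$, and (\ref{eq:DY}) gives
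\begin{equation}\label{eq:ratio}
\left|\log_s\frac{Y_\tau(x_j(\tau))}{Y_\tau(x_k(\tau))}-(t_k-t_j)\right|\le C_1 .
\end{equation}

\medskip
\emph{Step 4: every phase occurs.} Choose $j_0\in A$ with $x_{j_0}(0)$ largest, and put $\delta_j=\Phi_-(x_j(0))-\Phi_-(x_{j_0}(0))$. By periodicity it is enough to prove (\ref{eq:tie}) when $x^*=\Phi^{-1}(\theta)$ is close to $q$.

For any small $\tau'>0$ the orbit of $x_{j_0}(\tau')$ moves to the right through $U$ and passes $x^*$ after some number of steps. Take the least $\tau\le\tau'$ for which the orbit of $x_{j_0}(\tau)$ reaches $[x^*,1]$ within this number of steps. Then $\tau>0$, and by continuity of the path this orbit hits $x^*$ exactly. We obtain a sequence $\tau\to0$ and integers $l\to\infty$ with $g_\tau^l(x_{j_0}(\tau))=x^*$, the orbit remaining in $U$.

Along this sequence $g_\tau^l(x_j(\tau))\to\Phi^{-1}(\theta+\delta_j)$ for each $j\in A$. To see this, note that the orbits of $x_j$ and $x_{j_0}$ stay within a bounded number of steps of each other, and consider the integral of $1/(g_\tau(x)-x)$ from the orbit of $x_{j_0}$ to that of $x_j$. Fix a large $n_1$. Between the times $n_1$ and $l-n_1$ both orbits are close to $q$, so by (\ref{eq:dist}) the integral changes by a factor close to one. Now let $\tau\to0$ and then $n_1\to\infty$. The integral at time $n_1$ tends to $\delta_j$. The integral at time $l-n_1$ tends to $\Phi(x)-\theta$, where $x$ is the limit of $g_\tau^l(x_j(\tau))$ along any convergent subsequence. So $\Phi(x)=\theta+\delta_j$.

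The ratio in (\ref{eq:ratio}) is unchanged when both points are iterated in $U$. Applying Step 3 to this sequence and passing to the limit gives (\ref{eq:tie}).
\done

\section{Boxes of large period}\label{sect:large}
We now compute the increments of $m$ for the boxes of Lemma~\ref{lem:cyclic}. As is usual near a map with preperiodic critical points (cf.\ \cite{EE}), the rescaled induced maps converge to polynomials, and we describe these first.

Let $\nu=2^b$. Given $q_1,\dots,q_b\in(0,4]$ with $\prod_i2q_i=1$, put $q_{b+1}=q_1$ and
\[
Q=Q_b\circ\dots\circ Q_1,\qquad Q_i(\xi)=\xi^2+q_{i+1}-q_i^2 .
\]
These polynomials form a compact family $\mathcal Q$. Each is increasing and strictly convex on $[q_1,\infty)$, with a simple parabolic fixed point at $q_1$. Its outgoing coordinate $\Phi_Q:(q_1,\infty)\to\mathbb R$, normalized by $\Phi_Q(5)=0$, is analytic. Indeed the usual analytic Fatou coordinate has derivative asymptotic to $1/(Q(\xi)-\xi)$ at $q_1$, and so differs from $\Phi_Q$ by a constant. The Green function $\Gamma_Q=\lim\nu^{-n}\log Q^n$ is analytic with positive derivative on $(q_1,\infty)$. Put
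\[
\zeta_Q=\Gamma_Q\circ\Phi_Q^{-1},\qquad\psi_Q=\log_\nu\zeta_Q' .
\]
Then $\zeta_Q(\theta+1)=\nu\zeta_Q(\theta)$, so $\psi_Q(\theta+1)=\psi_Q(\theta)+1$.

\begin{lemma}\label{lem:level}
There is $e_0>0$, depending only on $b$, such that for all $Q\in\mathcal Q$ and $\beta\in\mathbb R$ the set
\[
\{\theta\in\mathbb R/\mathbb Z~|~{\rm dist}(\psi_Q(\theta)-\beta,\mathbb Z)\le e_0\}
\]
has Lebesgue measure less than $b^{-2}$.
\end{lemma}

\emph{Proof:} The limits defining $\Phi_Q'$ and $\Gamma_Q'$ are uniform in $Q$, so $\psi_Q(\theta)$ is continuous in $(Q,\theta)$. If the lemma were false, compactness would give $Q$ and $\beta$ with $\psi_Q-\beta\in\mathbb Z$ on a set of positive measure. This is impossible for a non-constant analytic function.
\done

\begin{lemma}\label{lem:profile}
Let $F_L$ be as in Lemma~\ref{lem:cyclic}, and let $f_L\in W(F_L)$ satisfy $g'(q)=1$. After passing to a subsequence and normalizing $\Phi$ suitably, there are $Q\in\mathcal Q$, $\theta_0\in\mathbb R$ and numbers $\chi_L>0$ such that the functions $m=m_L$ have the following property. Suppose that, along a further subsequence, $\theta_L\to\theta\notin\theta_0+\mathbb Z$ and $m_L(\theta_L')-m_L(\theta_L)$ is bounded. Then there are integers $n_L$ with
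\begin{equation}\label{eq:profile}
\big|m_L(\theta_L')-m_L(\theta_L)-\chi_L\nu^{n_L}(\theta_L'-\theta_L)\zeta_Q'(\theta)\big|\le K+o(1).
\end{equation}
\end{lemma}

\emph{Proof:} We usually omit the subscript $L$, and write $x\asymp y$ if $|x/y|$ is bounded away from zero and infinity as $L\to\infty$.

\medskip
\emph{Step 1: the limit map.} By Lemma~\ref{lem:conv} we may assume that $f_L\to f_\infty$ and $\pi_L\to\pi_\infty$, where $F_\infty$ is a model of $f_\infty$. In particular $f_\infty$ is non-constant and has $b$ distinct, and therefore simple, critical points. As $F_\infty$ has no periodic turning point, (F4) and Lemma~\ref{lem:conv}(i) show that all periodic orbits of $f_\infty$ in $I$ are repelling.

It follows that $\pi_\infty$ is a homeomorphism. Otherwise, by (F4), a non-degenerate fibre would eventually map into a periodic fibre. The orbit of this fibre contains no critical point, so an iterate maps it monotonically into itself and has a non-repelling fixed point there, a contradiction.

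\medskip
\emph{Step 2: rescaling.} By Lemma~\ref{lem:cyclic}(iii), $f^K$ has a fixed point $P$ converging to the repelling point $\pi_\infty^{-1}(\lim y_L)$. Its multiplier $\lambda$ tends to a limit greater than one. Let $w$ be a linearizing coordinate on a fixed neighbourhood of $P$, depending continuously on $f$.

Denote the critical points by $c^1,\dots,c^b$ in the order in which they are visited, with $c^1\in J$ and $c^{b+1}=c^1$. Let $R_i$ be the iterate of $f$ which follows the cycle from $c^i$ to $c^{i+1}$, written in coordinates centred at these points. Thus $g=R_b\circ\dots\circ R_1$. For $i<b$, the map $R_i$ is a fixed iterate, and by Lemma~\ref{lem:cyclic}(ii) its limit has a simple critical point at $0$. By Lemma~\ref{lem:cyclic}(ii) and (iii), $R_b$ is the composition of three maps: a fixed iterate with a simple critical point, multiplication of $w$ by $\lambda^{L-i_0}$ for a fixed $i_0$, and a fixed iterate which converges to a local diffeomorphism. Consequently the coordinate $w_c$ of $f^T(c^1)$ is $O(\lambda^{-L})$, and
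\begin{equation}\label{eq:R}
R_i(x)=B_i+A_ix^2(1+O(\rho)),\qquad R_i'(x)=2A_ix(1+O(\rho)),
\end{equation}
whenever $\rho=|x|+|A_i|x^2$ is small. Here $A_i\asymp1$ for $i<b$ and $A_b\asymp\lambda^L$.

Define non-zero numbers $r_i$ by $r_{i+1}=A_ir_i^2$ and $r_{b+1}=r_1$. They tend to zero, and $r=|r_1|$ satisfies $r^{\nu-1}\asymp\lambda^{-L}$. Use the coordinate $\xi=x/r_i$ at $c^i$.

Let $J_i$ be the fibre of $\pi$ containing $c^i$. These fibres shrink to points, and $R_i(J_i)\subset J_{i+1}$, so $\rho\to0$ on $J_i$. Their lengths in the coordinates $\xi$ therefore satisfy $|J_{i+1}|\ge(1-o(1))|J_i|^2/4$. Applying this to the longest shows that all are at most $4+o(1)$. Hence $B_i/r_{i+1}$ is bounded, and along a subsequence the rescaled maps $R_i$ converge in $C^2$ on compact sets to maps $\xi\mapsto\xi^2+{\rm const}$.

The orbit of $q$ passes through an end point of each $J_i$. Points just beyond this end point map outside $J_{i+1}$ and to larger values of $\xi$, so these are the upper end points in the coordinates $\xi$. Since $g'(q)=1$, the rescaled maps $g$ converge to some $Q\in\mathcal Q$. Normalize $\Phi$ to vanish at $\xi=5$. By (\ref{eq:dist}), $\Phi\to\Phi_Q$ in $C^1$ on compact subsets of $(q_1,\infty)$.

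\medskip
\emph{Step 3: escape from the box scale.} Pass to a subsequence on which $\log_\nu\log(1/r)$ converges modulo one, and choose $\theta_0$ so that $\log_\nu\zeta_Q(\theta_0)$ represents the limit. If $\theta\notin\theta_0+\mathbb Z$, there are integers $n=n_L\to\infty$ such that
\[
\nu^n\zeta_Q(\theta)/\log(1/r)\to e\in(1/\nu,1).
\]
For $\vartheta$ in a small fixed neighbourhood $\Theta$ of $\theta$, let $X(\vartheta)=g^n(\Phi^{-1}(\vartheta))$, and let $\xi_n(\vartheta)$ be its rescaled coordinate. We claim that
\begin{equation}\label{eq:green}
\nu^{-n}\log\xi_n\to\zeta_Q\quad\textrm{in }C^1(\Theta).
\end{equation}

Any fixed number of steps converges to the corresponding steps for $Q$, under which $\xi\to\infty$. Once $\xi$ is large, (\ref{eq:R}) shows that each $R_i$ replaces $\log\xi$ by $2\log\xi+O(1)$. By induction along the orbit this gives uniform convergence in (\ref{eq:green}). The induction also shows that (\ref{eq:R}) remains applicable: since $e<1$ and $\Theta$ is small, $r\xi_n\to0$.

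The derivative of $\nu^{-n}\log\xi_n$ is that of $\log\xi_0$ multiplied by one factor $xR_i'(x)/(2R_i(x))$ for each step. When $\xi$ is large this factor is
\[
1+O(\xi^{-2}+|x|+|R_i(x)|).
\]
Successive returns grow at least geometrically, and $R_i(x)=O(x^2)$ for $i<b$. So the errors from the time at which $\xi$ exceeds a large number $\Xi$ sum to $O(\Xi^{-2}+r\xi_n)$. This proves (\ref{eq:green}).

\medskip
\emph{Step 4: comparison with the model.} Let $w(\vartheta)$ be the linearizing coordinate of $f^T(X(\vartheta))$. The map $f^T$ passes once near each of the $b$ critical points, and $\xi_n\to\infty$, so
\[
w(\vartheta)-w_c=A'(r\xi_n(\vartheta))^\nu(1+o(1)),
\]
where $A'\asymp1$ does not depend on $\vartheta$. Thus $w\to0$. Also $w_c=O(r^{\nu-1})=o(w)$, because $e>1/\nu$.

Let $Z(w)$ be the distance between the images under $\pi$ of $P$ and of the point with coordinate $w$. The function $Z$ is monotonic on each side of $0$ and satisfies $Z(\lambda w)=s^KZ(w)$. Hence for $w,w'$ of the same sign
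\[
\left|\log_s\frac{Z(w')}{Z(w)}-\frac{K\log(w'/w)}{\log\lambda}\right|\le K .
\]
Since $\pi_\infty$ is a homeomorphism we also have $Z(w)\asymp Z(-w)$, and so $Z(w_c)=o(Z(w(\vartheta)))$. The map $f^{np+T}$ is monotonic between $q$ and $\Phi^{-1}(\vartheta)$, and $\pi(q)=\pi(c^1)$. Therefore
\[
s^{np+T+m(\vartheta)}=|\pi(f^T(X(\vartheta)))-\pi(f^T(c^1))|=Z(w(\vartheta))(1+o(1)).
\]
Put $\chi_L=K\nu/\log\lambda$. Combining the last three displayed formulae gives, uniformly for $\vartheta,\vartheta'\in\Theta$,
\[
\big|m(\vartheta')-m(\vartheta)-\chi_L\log(\xi_n(\vartheta')/\xi_n(\vartheta))\big|\le K+o(1).
\]
By (\ref{eq:green}), the increment of $m$ over any fixed subinterval of $\Theta$ tends to infinity. As $m$ is monotonic, the hypothesis forces $\theta_L'\to\theta$. The mean value theorem and (\ref{eq:green}) now give (\ref{eq:profile}).
\done

\section{Isentropes which are not path connected}\label{sect:main}
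By Proposition~\ref{prop:exit} and Lemma~\ref{lem:profile}, an exit would force $\psi_Q$ to be almost constant on a large set. Lemma~\ref{lem:level} rules this out.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $\epsilon_0$ be either sign. There is a dense set of $h\in[0,\log d]$ for which $\mathcal I(h)\cap\mathcal P^\circ$ contains two polynomials that cannot be joined by a path in $\mathcal I(h)$. For these $h$, neither $\mathcal I(h)$ nor $\mathcal I(h)\cap\mathcal P^\circ$ is path connected, and so neither is contractible.
\end{theorem}

\emph{Proof:} Let $H\subset(0,\log d)$ be an open interval. By Lemma~\ref{lem:regular} there is a regular map $G$ with entropy in $H$. This determines $\mathcal N$, $C_1$ and $K$. Choose $\Delta$ so large that
\begin{equation}\label{eq:Delta}
|x-1|\le(C_1+K+1)/\Delta\quad\textrm{implies}\quad x>0\ \textrm{ and }\ |\log_\nu x|\le e_0 .
\end{equation}
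Take a neighbourhood of $G$ in $\mathcal N$ on which the entropy lies in $H$ and no turning point reaches a turning point in fewer than $\Delta$ steps. This is possible by Definition~\ref{def:reg}(iii). Let $F_L$ be the maps given by Lemma~\ref{lem:cyclic} in this neighbourhood, so that $|t_j-t_k|\ge\Delta$ for $j\ne k$.

A path which starts in a box and ends outside it has a last point in the box, and this point is an exit. So by Lemma~\ref{lem:box} it is enough to show that some $W(F_L)$ has no exit.

Suppose that each has an exit $f_L$. Apply Lemma~\ref{lem:profile}, and let $A$ and $\delta_j$ be given by Proposition~\ref{prop:exit}. Pass to a subsequence on which $A$ is constant, each $\delta_k$ converges modulo one to some $\bar\delta_k$, and for each $j\ne k$ in $A$
\[
\log_\nu\left|\frac{t_k-t_j}{\chi_L(\delta_j-\delta_k)}\right|
\]
converges modulo one to some $\beta_{jk}$. If $\delta_j=\delta_k$ we interpret this expression as zero.

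Let $\theta$ be such that $\theta+\bar\delta_k\notin\theta_0+\mathbb Z$ for all $k\in A$. This excludes finitely many values modulo one. Some pair $(j,k)$ satisfies (\ref{eq:tie}) for infinitely many $L$. Subtracting the same integer from $\delta_j$ and $\delta_k$ does not affect (\ref{eq:tie}), so we may assume that $\delta_k\to\bar\delta_k$. Then (\ref{eq:tie}) and (\ref{eq:profile}) give
\[
\big|\chi_L\nu^{n_L}(\delta_j-\delta_k)\zeta_Q'(\theta+\bar\delta_k)-(t_k-t_j)\big|\le C_1+K+1
\]
for infinitely many $L$. Divide by $t_k-t_j$, take logarithms using (\ref{eq:Delta}), and let $L\to\infty$. The result is
\[
{\rm dist}\big(\psi_Q(\theta+\bar\delta_k)-\beta_{jk},\mathbb Z\big)\le e_0 .
\]
By Lemma~\ref{lem:level}, for each pair $(j,k)$ this holds on a subset of $\mathbb R/\mathbb Z$ of measure less than $b^{-2}$. There are fewer than $b^2$ pairs, so these sets cannot cover all but finitely many points of the circle. This is a contradiction.
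\done

\begin{corollary}
For every $d\ge3$ there is a dense set of $h\in[0,\log d]$ for which $\mathcal I(h)\cap\mathcal P^\circ$ is connected but not locally connected.
\end{corollary}

\emph{Proof:} The set is connected by the theorem of Bruin and van Strien \cite{BvS15}, and it is locally compact because the entropy is continuous on $\mathcal P^\circ$ \cite{MTr}. A connected, locally connected and locally compact metric space is path connected, so the result follows from Theorem~\ref{thm:main}.
\done

\section{Discussion}\label{sect:disc}
We have shown that in Milnor's monotonicity conjecture the word `connected' cannot be replaced by `path connected' or `contractible' in any degree above two. Families of plateau maps realize all the kneading data of polynomials and have contractible isentropes, so the difference is not combinatorial. It comes from the time lag between critical orbits at a saddle-node, a smooth invariant which kneading data do not determine.

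The proof uses compactness, and gives no explicit bound on the period beyond which the boxes have no exit. It also leaves open a weaker form of the original question. The closure of the graph of $\sin(1/x)$, $0<x\le1$, is not path connected, but it is a decreasing intersection of closed discs. It would be interesting to know whether every polynomial isentrope is a decreasing intersection of closed cells in the same way.

\end{document}
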